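\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Pp}{\mathcal P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\alg}{\mathrm{alg}}

\begin{document}

\title[The index of Brauer classes on real surfaces]{The index of Brauer classes on real surfaces:\\ an FKMM-invariant for homogeneous varieties}
\author{Claude}
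\date{Autonomous unpublished manuscript}

\thanks{{\bf MSC2020} Primary: 14F22; Secondary: 14P25, 11E72, 11E81}
\thanks{{\bf Keywords.} Period-index problem, real surface, ``Quaternionic'' vector bundle, FKMM-invariant, quadratic form.}

\begin{abstract}
We solve the period-index problem for function fields of real algebraic surfaces by determining the index of every Brauer class, ramified or not. The answer involves a condition along the ramification curves and one global sign invariant, modelled on the FKMM-invariant of ``Quaternionic'' vector bundles. More generally, we prove that this invariant is the only obstruction to a local-global principle for projective homogeneous varieties of classical type whose geometric Picard group is generated by one line bundle defined over the ground field. This also decides the isotropy of all quadratic forms of dimension at least five over such fields.
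\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the \emph{period-index problem} for a field $K$ which is finitely generated of transcendence degree two over $\R$. By de Jong's theorem \cite{dJ} and a norm argument, a class $\alpha\in\Br(K)$ of period $n$ has index $n$ or $2n$, and index $n$ when $n$ is odd. For even $n$ both values occur, as Albert's biquaternion division algebras over $\R(x,y)$ show. The problem is to decide between them. O.~Benoist did so in two situations: when $\alpha$ vanishes at all real points, and when $\alpha$ is unramified \cite[Theorems 0.4 and 0.5]{Be}. To our knowledge no criterion has been available for the remaining classes, which include Albert's. Our aim is to provide one.

\medskip

The idea comes from the classification of time-reversal symmetric Bloch-bundles by G.~De Nittis and K.~Gomi \cite{DG}, which builds on \cite{FKMM}. The determinant of a ``Quaternionic'' bundle of even rank is a ``Real'' line bundle with a canonical trivialization over the fixed points. This pair defines the \emph{FKMM-invariant}. Once it is fixed, the structure group is simply connected and no further obstruction arises in low dimension \cite[Theorem 1.2]{DG}. Now a module over an Azumaya algebra is a ``Quaternionic'' object at each real point where the algebra does not split. We show that the same two-step mechanism governs the existence of such modules. The main results are the following:
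\begin{itemize}
\item We attach an FKMM-invariant to a class of projective homogeneous varieties over $K$, and prove that it is the only obstruction to passing from local points to a rational point.
\item We compute the index of every class in $\Br(K)$.
\item We give a criterion for the isotropy of quadratic forms of dimension at least $5$ over $K$, and show that the global obstruction already occurs over $\R(x,y)$.
\end{itemize}

A \emph{model} of $K$ is a smooth projective connected $\R$-surface $S$ with function field $K$. A \emph{point} $P$ of $S$ will mean a closed point or a prime divisor, and $K_P$ is the fraction field of the henselization of $\Oo_{S,P}$. We call a semisimple simply connected group \emph{admissible} if it has no factor of type $E_6$, $E_7$, $E_8$ or trialitarian $D_4$.

\begin{definition}[Homogeneous cone]\label{def:cone}
Let $\bar Y$ be a projective homogeneous variety under an admissible, absolutely almost simple $K$-group $G$. Assume that $\Pic(\bar Y_{\bar K})\simeq\Z$ is generated by an ample line bundle $\Oo(1)$ defined over $K$. The complement $Y$ of the zero section in $\Oo(-1)$ is called a \emph{homogeneous cone}. An \emph{adapted model} is a model $S$ with a strict normal crossings divisor $\Delta=\bigcup_j\Delta_j$ such that $G$, $\bar Y$ and $\Oo(1)$ extend over $U:=S\setminus\Delta$ to a semisimple group scheme, a projective homogeneous scheme and a line bundle.
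\end{definition}

Adapted models exist by resolution of singularities. Set
$$
\Theta:=\{s\in U(\R)\ |\ Y_s(\R)\text{ is disconnected}\},
$$
and let $\Theta^\circ$ be the interior of the closure of $\Theta$ in $S(\R)$. Let $H^1_{\alg}\subset H^1(\Theta^\circ,\Z_2)$ consist of the restrictions of the classes $w_1(\mathcal L(\R))$ with $\mathcal L\in\Pic(S)$. When $Y$ has a point over every $K_P$, Section \ref{sec:inv} constructs its \emph{FKMM-invariant}
$$
\kappa(Y)\;\in\;H^1(\Theta^\circ,\Z_2)/H^1_{\alg}.
$$
It is the class of the double cover formed by the components of the $Y_s(\R)$, extended across $\Delta$ with the help of local points.

\begin{theorem}[Completeness of the FKMM-invariant]\label{th:main}
Let $Y$ be a homogeneous cone and $(S,\Delta)$ an adapted model. Then $Y(K)\neq\emptyset$ if and only if $Y(K_P)\neq\emptyset$ for all points $P$ of $S$ and $\kappa(Y)=0$.
\end{theorem}

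The proof is given in Section \ref{sec:proof}. It rests on a realization theorem for simply connected structure groups (Theorem \ref{th:real}), whose proof is postponed to Section \ref{sec:real}.

Let now $\alpha\in\Br(K)$ have even period $n$, and let $A$ be a central simple algebra of degree $2n$ in this class. The variety $\bar Y$ of right ideals of reduced dimension $n$ in $A$ has a point over a field $k$ exactly when $\ind(\alpha_k)$ divides $n$. Its Pl\"ucker line bundle is defined over $K$ because $n\alpha=0$. We obtain a homogeneous cone $Y$ under $\mathrm{SL}_1(A)$, and we write $\kappa(\alpha):=\kappa(Y)$. In this case $\Theta$ is the set of $s\in U(\R)$ with $\alpha(s)\neq0$ (Remark \ref{rk:det}).

\begin{theorem}[The index of a Brauer class]\label{th:index}
Let $\alpha\in\Br(K)$ have even period $n$, and let $e_j$ be the order of its residue along $\Delta_j$. Then $\ind(\alpha)=n$ if the following two conditions hold, and $\ind(\alpha)=2n$ otherwise:
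\begin{enumerate}
\item[(i)] $n/e_j$ is even for every $\Delta_j$ which meets $\Theta^\circ$;
\item[(ii)] $\kappa(\alpha)=0$.
\end{enumerate}
\end{theorem}

Condition (i) is equivalent to the existence of local points, so that $\kappa(\alpha)$ is defined whenever (i) holds. A second example of a homogeneous cone is the set of non-zero isotropic vectors of a quadratic form $q$ of dimension $d\geqslant5$, with $G=\mathrm{Spin}(q)$. Here $\Theta$ is the locus where $q$ has signature $(1,d-1)$ or $(d-1,1)$, and $\kappa(q)$ measures the failure of time-orientability.

\begin{theorem}[Isotropy of quadratic forms]\label{th:quad}
Let $q$ be a diagonal form of dimension at least $5$ over $K$ whose coefficients are invertible on $U$. Then $q$ is isotropic if and only if it is isotropic over $K_D$ for every prime divisor $D$ of $S$ and $\kappa(q)=0$. In particular, every totally positive form of dimension $4$ over $K$ represents every totally positive element of $K$.
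\end{theorem}

Theorems \ref{th:index} and \ref{th:quad} are proved in Section \ref{sec:appl}. Table \ref{tab} summarizes the outcome for Brauer classes.

\begin{table}[h]
\centering
\begin{tabular}{|l||l|l|}
\hline
Class $\alpha$ of even period $n$ & $\ind(\alpha)=n$ & Source\\
\hline\hline
$\Theta=\emptyset$ & always & \cite[Theorem 0.4]{Be}\\
\hline
unramified & iff a sign class vanishes & \cite[Theorem 0.5]{Be}\\
\hline
arbitrary & iff (i) and (ii) hold & Theorem \ref{th:index}\\
\hline
\end{tabular}
\vspace{2mm}
\caption{The period-index problem for real surfaces.}\label{tab}
\end{table}

We close the introduction with a comparison with earlier work. For unramified classes the obstruction in $H^1(\Theta,\Z_2)$ was discovered by Benoist, who proved its completeness by Hodge theory. Theorem \ref{th:index} contains his two criteria, with a different proof. For quadratic forms, his equality $u(K)=4$ concerns forms of signature zero, and Beraldo's proof of Lang's conjecture \cite{Ber} concerns non-real fields. Theorem \ref{th:quad} allows arbitrary signatures. The failure of the local-global principle for isotropy over complex function fields is studied in \cite{AS}. Over function fields of real curves, the counterpart of $\kappa$ is the reciprocity obstruction of Colliot-Th\'el\`ene and Ducros \cite{CT,Du}.

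The plan of fibring the surface and finding a point on a rationally connected moduli space of twisted bundles is Lieblich's \cite{Li}. To carry it out over $\R$ we use the tight approximation theorem from the recent preprint of Wu \cite{Wu}, which answers a question of Benoist and Wittenberg \cite{BW} and builds on \cite{Go,DGX}. That theorem needs a smooth section over the real locus of the base as an input. Our main task is to construct one, through the singular fibres as well, out of the FKMM data. For the singular fibres we use field patching \cite{HHK1,HHK2}, in the manner of \cite{CTPS}. The ground field $\R$ cannot be replaced by an arbitrary real closed field, by \cite[Proposition 0.7]{Be}.

\section{Homogeneous spaces and their real orbits}

\subsection{A short reminder of known results}

All fields have characteristic zero, $\vcd(k)$ is the cohomological dimension of $k(\sqrt{-1})$, and $k_v$ is the real closure of $k$ at an ordering $v$. We use semialgebraic geometry as in \cite{BCR}, together with the following four results.

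\begin{enumerate}
\item[(T1)] \cite{Sch} Let $\vcd(k)\leqslant1$ and let $G$ be a connected linear $k$-group. A homogeneous space of $G$ with a point over every $k_v$ has a $k$-point. The set $H^1(k,G)$ is in bijection with the locally constant families in $\prod_vH^1(k_v,G)$.

\item[(T2)] \cite{BP1,BP2} Let $\vcd(k)\leqslant2$ and let $G$ be admissible. Then the map $H^1(k,G)\to\prod_vH^1(k_v,G)$ is injective.

\item[(T3)] \cite{HHK1,HHK2} Consider a regular projective curve over $\R[[t]]$. Let $\mathcal Q$ be a finite set of points of the reduced closed fibre which contains its singular points and meets every component. Let $\widehat K_Q$, $\widehat K_W$ and $\widehat K_\wp$ be the patching fields attached to the points $Q\in\mathcal Q$, the components $W$ of the complement of $\mathcal Q$, and the branches $\wp$ of $W$ at $Q$. The function field is the inverse limit of these fields. Every family $g_\wp\in\GL_N(\widehat K_\wp)$ can be written as $g_\wp=g_W^{-1}g_Q$, with $g_W\in\GL_N(\widehat K_W)$ and $g_Q\in\GL_N(\widehat K_Q)$.

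\item[(T4)] \cite[Theorem 1]{Wu}, \cite[Section 2]{BW} Let $B$ be a smooth projective connected curve over $\R$. Let $\mathcal Y\to B$ be proper and flat, with $\mathcal Y$ regular and with geometrically rationally connected generic fibre. Every $C^\infty$ section of $\mathcal Y(\R)\to B(\R)$ is a $C^\infty$ limit of algebraic sections which share its jets of any given order at any given finite set. If $B(\R)=\emptyset$, the rational points of the generic fibre are Zariski dense.
\end{enumerate}

\subsection{Orientations}

Let $X$ be a homogeneous space of $\GL_N$ over $K$ with admissible stabilizers. Over a dense open subset $U$ of a model, $X$ extends to a smooth homogeneous scheme with semisimple stabilizers. We denote this scheme again by $X$, and we allow $U$ to shrink.

\begin{definition}[Orientation]
An \emph{orientation} of $X$ is a union $O$ of connected components of $X(\R)$ which meets each fibre over $U(\R)$ in exactly one $\GL_N(\R)$-orbit. Let $k$ be a field with a morphism $\Spec k\to U$. A point $x\in X(k)$ \emph{induces} $O$ if $x\in O(k_v)$ for every ordering $v$ of $k$.
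\end{definition}

Here $O(k_v)$ is the extension of the semialgebraic set $O$. The property of inducing $O$ is preserved by field extensions, and it is vacuous for non-real fields.

\begin{lemma}\label{lem:orb}
\begin{enumerate}
\item[(i)] If $\vcd(k)\leqslant2$, two points of $X(k)$ inducing $O$ lie in the same $\GL_N(k)$-orbit.
\item[(ii)] If $\vcd(k)\leqslant1$, some point of $X(k)$ induces $O$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $x\in X(k)$ has stabilizer $G_x$, the orbits in $X(k)$ are in bijection with $H^1(k,G_x)$, by Hilbert's Theorem 90. So (i) follows from (T2), and (ii) from the two assertions of (T1).
\end{proof}

The next result plays the role of the extension of sections from the fixed locus in \cite[Section 4.1]{DG}: for a simply connected structure group, the data on the real locus can always be completed.

\begin{theorem}[Realization of orientations]\label{th:real}
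Let $O$ be an orientation of $X$. Suppose that there is a model $S$ such that, for every point $P$ of $S$, some point of $X(K_P)$ induces $O$. Then some point of $X(K)$ induces $O$.
\end{theorem}

If $S'\to S$ is a blow-up and $P'$ lies over $P$, then $K_P\subset K_{P'}$. The hypothesis therefore passes from $S$ to $S'$.

\section{The FKMM-invariant}\label{sec:inv}

In this section $Y$ is a homogeneous cone with an adapted model $(S,\Delta)$, and $Y(K_P)\neq\emptyset$ for all $P$.

\subsection{The determinant construction}

For every field $k\supset K$ the group $G(k)$ is transitive on $\bar Y(k)$ \cite{BoT}. Any two points of $Y(k)$ are thus related by
\begin{equation}\label{eq:f}
y'=f\cdot gy,\qquad f\in k^*,\quad g\in G(k).
\end{equation}
Let $s\in U(\R)$. Specializing a $K_s$-point shows that $\bar Y_s(\R)\neq\emptyset$. The group $G_s(\R)$ is connected, because $G_s$ is simply connected, and it is transitive on $\bar Y_s(\R)$. Hence $Y_s(\R)$ is either connected or has two components exchanged by $-1$. The set $\Theta$ is open and closed in $U(\R)$, and the components form a double cover
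$$
\widetilde\Theta\longrightarrow\Theta .
$$
At an ordering lying in $\Theta$, the two points in \eqref{eq:f} belong to the same sheet if and only if $f>0$.

\begin{remark}[The ``Quaternionic'' case]\label{rk:det}{\upshape
Let $Y$ be the cone attached to $\alpha$ in the introduction. If $\alpha(s)\neq0$, then $A_s\otimes\C=\mathrm{End}(E)$, where $E=\C^{2n}$ carries an antilinear map $J$ with $J^2=-1$. A real point of $Y_s$ is a $J$-stable subspace $E'$ of dimension $n$ together with a non-zero real vector of $\det E'$. For a quaternionic basis $e_1,\dots,e_{n/2}$ of $E'$, the vector
$$
e_1\wedge Je_1\wedge\dots\wedge e_{n/2}\wedge Je_{n/2}
$$
depends on the basis only through a positive factor. This is the canonical section of \cite[Section 3.2]{DG}, and it separates the two components of $Y_s(\R)$. If $\alpha(s)=0$, then $Y_s(\R)$ retracts onto an oriented Grassmannian and is connected.
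}\hfill$\blacktriangleleft$
\end{remark}

\subsection{Construction of the invariant}

Choose $y_j\in Y(K_{\Delta_j})$ for each $j$. Near all but finitely many points of $\Delta_j(\R)$, the point $y_j$ is a Nash section of $Y$ on both sides of $\Delta_j$. Where both sides lie in $\Theta$, we glue the two sheets containing $y_j$ to each other, and likewise the two other sheets. This extends $\widetilde\Theta$ to the complement of a finite subset of $\Theta^\circ$.

\begin{lemma}\label{lem:local}
For each $p\in S(\R)$ there are a point $y_p\in Y(K_p)$ and a disc $N$ around $p$ such that $y_p$ defines a continuous section of the extended cover over $(N\cap\Theta^\circ)\setminus\{p\}$.
\end{lemma}
\begin{proof}
Start with any $y_p$, and let $\mathfrak p$ be a height one prime of the henselian local ring at $p$. If $\mathfrak p$ is not a branch of $\Delta$, the image of $y_p$ in $\bar Y$ is regular at $\mathfrak p$, by properness. Then $y_p$ has an order of vanishing at $\mathfrak p$, which is zero for almost all $\mathfrak p$. If $\mathfrak p$ is a branch of $\Delta_j$, write $y_p=f\cdot gy_j$ over the henselization of $K_p$ at $\mathfrak p$, and take the valuation of $f$ as the order.

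The local ring is factorial. After multiplying $y_p$ by an element of $K_p^*$ we may thus assume that all these orders vanish. Then $y_p$ is a Nash section of $Y$ on $N\setminus(\Delta(\R)\cup\{p\})$ for small $N$. It is compatible with the gluing, because a unit has the same sign on the two sides of a half-branch.
\end{proof}

In particular the cover has no monodromy around the missing points, and it extends to all of $\Theta^\circ$. By \eqref{eq:f}, another choice of $y_j$ either preserves the gluing along $\Delta_j$ or reverses it along the whole of $\Delta_j$, according to the parity of the valuation of $f$. The class of the cover then changes by a multiple of $w_1(\Oo(\Delta_j))$.

\begin{definition}[FKMM-invariant]
The \emph{FKMM-invariant} $\kappa(Y)$ is the class of the extended double cover in $H^1(\Theta^\circ,\Z_2)/H^1_{\alg}$.
\end{definition}

\subsection{Completeness of the invariant}\label{sec:proof}

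\begin{proof}[Proof of Theorem \ref{th:main}]
Suppose that $y\in Y(K)$, and take $y_j=y$ for all $j$. Let $D$ be the closure in $S$ of the divisor of $y$ on $U$. Away from a finite set, $y$ gives a section of the cover off $D$ which changes sheet exactly across the components of odd multiplicity. So the cover has class $w_1(\Oo(D))$ on the complement of a finite set, and hence on $\Theta^\circ$. Thus $\kappa(Y)=0$.

Conversely, suppose that the cover has class $w_1(\Oo(D))$ for a divisor $D$ on $S$. The canonical rational section of $\Oo(D)$ then gives a section $o$ of the cover over $\Theta^\circ\setminus D(\R)$, which changes sheet exactly across the components of odd multiplicity. We claim that for every point $P$ some element of $Y(K_P)$ lies in the sheet $o$ at all orderings of $K_P$ which lie in $\Theta$. This is clear if $K_P$ is not real. Otherwise let $\delta$ be a local equation of $D$ at $P$.

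If $P=p\in S(\R)$, then $\delta y_p$ and $o$ differ by a locally constant sign on $(N\cap\Theta^\circ)\setminus\{p\}$. Choose coordinates $x,y$ at $p$ with $\Delta\subset\{xy=0\}$. The set in question is empty, or connected, or the union of two opposite open quadrants. The sign can therefore be corrected by one of the factors $\pm1,\pm x$.

If $P$ is a prime divisor, take $y'=y_j$ when $P=\Delta_j$. When $P\not\subset\Delta$, take for $y'$ a point of $Y$ which is regular at $P$. Then $\delta y'$ and $o$ differ by a sign which is the same on the two sides of $P$ wherever both sides lie in $\Theta$. This defines a locally constant sign function on an open and closed set of orderings of $\R(P)$. By Witt's theorem on real curves it is the sign of an element of $\R(P)^*$. A lift of this element to a unit corrects the sign, and the claim is proved.

Let $V$ be the variety of pairs $(y,Q)$, where $y\in Y$ and $Q$ is a parabolic subgroup opposite to the stabilizer of the image of $y$ in $\bar Y$. Since $\Oo(1)$ corresponds to a fundamental weight, $V$ is homogeneous under $G$ and its stabilizers are derived groups of Levi subgroups. These are simply connected and admissible. The fibres of $V\to Y$ are torsors under unipotent groups. So this map is surjective on points over any field, and bijective on components of real fibres. Each component of a real fibre of $V$ is a single orbit of the connected group $G_s(\R)$.

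Choose an embedding $G\subset\GL_N$ and put $X:=\GL_N\times^GV$. Select in each real fibre of $V$ the component given by $o$ over $\Theta$, and the unique component elsewhere. The $\GL_N(\R)$-translates of these components form an orientation $O$ of $X$ over a dense open subset of $U\setminus D$. By the claim, $O$ satisfies the hypothesis of Theorem \ref{th:real}, so it is induced by some $x\in X(K)$.

The image of $x$ in $\GL_N/G$ defines a $G$-torsor over $K$. It is trivial over every real closure, since there $x$ can be moved into $V$. By (T2) it is trivial. Hence a $\GL_N(K)$-translate of $x$ lies in $V(K)$, and $Y(K)\neq\emptyset$.
\end{proof}

\section{Realization of orientations}\label{sec:real}

This section is devoted to the proof of Theorem \ref{th:real}. Let $F\subset K$ be the algebraic closure in $K$ of a subfield $\R(t)$, and write $F=\R(B)$ with $B$ a smooth projective curve. After blowing up we have a morphism $S\to B$. Its generic fibre $C$ is a smooth projective geometrically connected curve over $F$. Put $C^\circ:=C\times_SU$. For $b\in B(\R)$, let $F_b$ and $\widehat F_b\simeq\R((t))$ be the henselization and the completion of $F$ at $b$.

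\subsection{A neighborhood of a real fibre}

\begin{proposition}\label{prop:patch}
Let $b\in B(\R)$ and $k=\widehat F_b$. There is a point $x\in X(k(C))$ which induces $O$ over the completion of $k(C)$ at every closed point of $C_k$.
\end{proposition}
\begin{proof}
We apply (T3) to $S\times_B\Spec\R[[t]]$. For each component $D$ of the fibre over $b$, choose $x_D\in X(K_D)$ inducing $O$. This point is defined over the function field of an \'etale $S$-scheme which has a section over a dense open subset $W$ of $D$. By Hensel's lemma that function field embeds in $\widehat K_W$, and in $K_Q$ for every closed point $Q\in W$. We write $x_W$ for the resulting point of $X(\widehat K_W)$.

The set of real points where $x_D$ is defined and lies outside $O$ is semialgebraic. Its closure contains no arc of $W(\R)$, because $x_D$ induces $O$ over $K_D$. After removing finitely many points from $W$, the point $x_D$ thus induces $O$ over $K_Q$ for all $Q\in W$. Shrink the sets $W$ further, so that the complement $\mathcal Q$ of their union is as in (T3). For $Q\in\mathcal Q$ choose $x_Q\in X(K_Q)\subset X(\widehat K_Q)$ inducing $O$.

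Each field $\widehat K_\wp$ is isomorphic to $\R((u_1))((u_2))$ or $\C((u_1))((u_2))$, and it contains $K_Q$ and $K_D$. By Lemma \ref{lem:orb} (i) we have $x_W=g_\wp x_Q$ for some $g_\wp\in\GL_N(\widehat K_\wp)$. Write $g_\wp=g_W^{-1}g_Q$. The points $g_Wx_W$ and $g_Qx_Q$ agree on all branches, so they come from a point $x\in X(k(C))$.

A closed point of $C_k$ specializes to a closed point $Q$ of the fibre over $b$. The corresponding completion contains the fraction field of $\widehat\Oo_{S,Q}$. Over this field $x$ is a translate of $x_Q$ or of $x_W$, both of which induce $O$.
\end{proof}

\subsection{The moduli space on the generic curve}

The quotient stack $[X/\GL_N]$ is a gerbe over $C^\circ$, with a tautological vector bundle $\mathcal V$ of rank $N$. A point $c\in C\setminus C^\circ$ is a prime divisor of $S$. Choose $x_c\in X(K_c)$ inducing $O$, a parahoric model $\Pp_c$ of its stabilizer, and a $\Pp_c$-stable lattice in $K_c^N$. Gluing in the classifying stack of $\Pp_c$ by means of $x_c$, we extend the gerbe and $\mathcal V$ over $C$. Let $\Mm$ be the $F$-stack of sections of the extended gerbe over $C$.

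Let $R\supset F$ be real closed. A point of $\Mm(R)$ is \emph{of type $O$} if its value at every point of $C^\circ(R)$ is the orbit selected by $O$. In a family parametrized by a variety $T$, this condition defines a union of semialgebraically connected components of $T(R)$. A point over an arbitrary field is of type $O$ if it is so over every real closure.

\begin{lemma}\label{lem:ext}
If $k=\widehat F_b$ or $k=\bar F$, then $\Mm(k)$ contains a point of type $O$.
\end{lemma}
\begin{proof}
Take $x\in X(k(C))$ from Proposition \ref{prop:patch} in the first case, and from (T1) in the second. It defines a section away from finitely many closed points $c'$ of $C_k$.

At each such $c'$ there is a section over $\widehat\Oo_{c'}$ whose generic fibre induces $O$. If $c'$ lies over $c\notin C^\circ$, we take the one given by $x_c$. If $c'\in C^\circ_k$, the residue field has $\vcd\leqslant1$. Lemma \ref{lem:orb} (ii) then gives a point over the residue field, which we lift by Hensel's lemma. The lift induces $O$ because $O$ is open.

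The completion at $c'$ has $\vcd\leqslant2$. By Lemma \ref{lem:orb} (i) the local section is generically isomorphic to $x$, so the two can be glued. The result is of type $O$, since $O$ is closed and is induced over every completion.
\end{proof}

Over a finite extension of $F$ the gerbe therefore has a section. Then $\Mm$ becomes the stack of torsors under a smooth affine group scheme on a projective curve. It follows that $\Mm$ is a smooth algebraic stack, locally of finite type over $F$ \cite[Proposition 1]{He}.

\begin{lemma}[Sections of the same type]\label{lem:line}
Let $k\supset F$ be real closed or algebraically closed. Any two points $\sigma_0,\sigma_1\in\Mm(k)$ of type $O$ are the values at $0$ and $1$ of a morphism $\mathbb A^1_k\to\Mm$.
\end{lemma}
\begin{proof}
Both generic fibres induce $O$ over $k(C)$, and $\vcd k(C)\leqslant1$. They are therefore isomorphic, and we identify them. The two sections then agree away from finitely many closed points $c$.

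Let $\Pp$ be the automorphism group of $\sigma_0$ over $\widehat\Oo_c$, and let $L$ be the fraction field of this ring. The group scheme $\Pp$ is parahoric, and $\sigma_1$ defines a generically trivial $\Pp$-torsor. This torsor is trivial by Lemma \ref{lem:BT} (i). So $\sigma_1$ arises from $\sigma_0$ by regluing at each $c$ with an element $g_c\in\Pp(L)$, which matters only modulo $\Pp(\widehat\Oo_c)$.

By Lemma \ref{lem:BT} (ii) we may take $g_c=\prod_l\exp(n_l)$, with $n_l$ nilpotent. Beauville--Laszlo gluing with the elements $\prod_l\exp(\theta n_l)\in\Pp(L[\theta])$ gives the required family.
\end{proof}

In particular $\Mm$ is geometrically connected. Being smooth, it is geometrically irreducible.

\begin{proposition}\label{prop:Z}
There is a smooth geometrically integral affine $F$-variety $Z$ with a morphism $Z\to\Mm$ such that, for a smooth compactification $\bar Z$:
\begin{enumerate}
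\item[(i)] $\bar Z$ is geometrically rationally connected.
\item[(ii)] Let $R\supset F$ be real closed. Any two points of $Z(R)$ of type $O$ are the values at $0$ and $1$ of a morphism $\gamma:\mathbb P^1_R\to\bar Z_R$ such that $\gamma(\theta)$ lies in $Z$ and is of type $O$ for almost all $\theta\in R$.
\item[(iii)] For every $b\in B(\R)$, the set $Z(F_b)$ contains a point of type $O$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Mm'\subset\Mm$ be a non-empty quasi-compact open substack. Choose $m$ so that, for every geometric point of $\Mm'$, the twist $\mathcal V(m)$ on $C$ is globally generated and has vanishing $H^1$. The spaces $H^0(C,\mathcal V(m))^N$ form a vector bundle $\mathbb V\to\Mm'$. Consider the open part of $\mathbb V$ where the $N$ sections are generically a basis. Its objects have no automorphisms, so it is an algebraic space, smooth and geometrically irreducible. Let $Z$ be a dense affine open subscheme of it.

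Let $k$ be real closed or algebraically closed, and take two points of $Z(k)$ of type $O$. Join their images by a morphism $\mathbb A^1_k\to\Mm$ as in Lemma \ref{lem:line}. The preimage of $\Mm'$ is an affine open subset of $\mathbb A^1_k$ containing $0$ and $1$. Over it the pullback of $\mathbb V$ has a section with the prescribed values at $0$ and $1$. This gives a rational curve in $\bar Z$ through the two points and proves (i). It also proves (ii), since the type is constant along the semialgebraically connected set $\mathbb A^1(R)$.

For (iii), let $k=\widehat F_b$. Lift the point given by Lemma \ref{lem:ext} to a $k$-point of a smooth atlas of $\Mm_k$ \cite[Th\'eor\`eme 6.3]{LMB}. The nearby $k$-points are of type $O$, and by the implicit function theorem they are Zariski dense in a component of the atlas. One of them therefore maps to the image of $Z$, which is open and dense in $\Mm$. The fibre of $Z$ over it is a non-empty open subset of an affine space, so it has a $k$-point. Finally, $Z(F_b)$ is dense in $Z(k)$ and the type is locally constant.
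\end{proof}

\subsection{Gluing along the real locus of the base}

\begin{proof}[Proof of Theorem \ref{th:real}]
It suffices to find a point of $Z(F)$ of type $O$. Indeed, its generic fibre comes from a point of $X(K)$, which then induces $O$. If $B(\R)=\emptyset$, this follows from (T4) and Proposition \ref{prop:Z} (i). Assume from now on that $B(\R)\neq\emptyset$.

Let $\mathcal Y\to B$ be a regular projective model of $\bar Z$. Over a dense open subset $B^\circ\subset B$, the variety $Z$ and its universal section spread out to an open subscheme $\mathcal Z\subset\mathcal Y$. By Hardt's theorem we may also assume that $U(\R)\to B(\R)$ is a locally trivial fibration over $B^\circ(\R)$. The points of type $O$ then form a union $\Omega$ of components of $\mathcal Z(\R)$. This is an open semialgebraic subset of $\mathcal Y(\R)$.

Call a $C^\infty$ section of $\mathcal Y(\R)$ over an open subset of $B(\R)$ \emph{good} if it takes values in $\Omega$ outside a finite set, and is a Nash map near that set. By Proposition \ref{prop:Z} (iii) and properness, every $b\in B(\R)$ has a neighborhood carrying a good Nash section. Finitely many such intervals cover $B(\R)$.

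Let $s_0,s_1$ be good Nash sections on two overlapping intervals, and let $b'$ be a point of the overlap. The right half-branch at $b'$ is an ordering of $F$, with real closure $R$. The germs of $s_0$ and $s_1$ are points of $Z(R)$ of type $O$. Join them by a curve $\gamma$ as in Proposition \ref{prop:Z} (ii). On a short interval $I$ to the right of $b'$, this curve spreads out to a Nash map
$$
\gamma:[0,1]\times I\longrightarrow\mathcal Y(\R)
$$
over $I$, with $\gamma(0,\cdot)=s_0$ and $\gamma(1,\cdot)=s_1$. It takes values in $\Omega$ outside finitely many disjoint Nash graphs in $(0,1)\times I$.

Choose a smooth function $\chi:I\to[0,1]$ which equals $0$ near the left end and $1$ near the right end. We can arrange that its graph meets the exceptional graphs in finitely many points, near which $\chi$ is a Nash function. Then $b\mapsto\gamma(\chi(b),b)$ is a good section which passes from $s_0$ to $s_1$. Doing this on each consecutive overlap, we obtain a good section $s$ over all of $B(\R)$.

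Embed $\mathcal Y(\R)$ in a Euclidean space as a Nash submanifold. By {\L}ojasiewicz's inequality there are $r$ and $\varepsilon>0$ such that, near each of the finitely many exceptional points $b_0$,
$$
\operatorname{dist}\big(s(b),\,\mathcal Y(\R)\setminus\Omega\big)\;\geqslant\;\varepsilon\,|b-b_0|^r .
$$
By (T4) there is an algebraic section $s'$ which has the same $r$-jets as $s$ at these points and is arbitrarily $C^r$-close to $s$. Taylor's formula near the exceptional points, and compactness away from them, give $s'(b)\in\Omega$ for all non-exceptional $b$. Hence $s'$ is a point of $Z(F)$ of type $O$.
\end{proof}

\section{Brauer classes and quadratic forms}\label{sec:appl}

\subsection{The index of a Brauer class}

\begin{proof}[Proof of Theorem \ref{th:index}]
By Theorem \ref{th:main} it suffices to show that (i) holds if and only if $\ind(\alpha_{K_P})$ divides $n$ for all points $P$.

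Let $P=D$ be a prime divisor with uniformizer $\pi$. Over $K_D$ write $\alpha=\alpha_0+(\chi,\pi)$, where $\alpha_0\in\Br(\R(D))$ and the residue $\chi$ has order $e$. Let $k_\chi$ be the cyclic extension of $\R(D)$ defined by $\chi$. Nakayama's formula gives
$$
\ind(\alpha_{K_D})=e\cdot\ind(\alpha_0\otimes k_\chi).
$$
By the theorems of Tsen and Witt the last factor is $1$ or $2$, and it is $2$ exactly when $\alpha_0$ is non-zero at some ordering of $k_\chi$.

An ordering of $\R(D)$ extends to $k_\chi$ exactly when $\alpha$ takes the same value on the two sides of $D$, and that value is then the value of $\alpha_0$. So $\ind(\alpha_{K_D})=2e$ if $D$ meets $\Theta^\circ$ in an arc, and $\ind(\alpha_{K_D})=e$ otherwise. For $D\not\subset\Delta$ we have $e=1$, and there is no condition. The conditions at the divisors thus amount to (i).

It remains to see that (i) implies the conditions at a closed point $p$. Choose parameters $x,y$ at $p$ with $\Delta\subset\{xy=0\}$. If $p$ is not real, then $\alpha_{K_p}$ is a multiple of the symbol $(x,y)_n$, and its index divides $n$.

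If $p$ is real, the residue along $y=0$ is the quadratic character of one of $\pm1,\pm x$. After subtracting the corresponding quaternion algebra, the residue along $x=0$ is unramified at $p$, so it is the character of $\pm1$. By purity, $\alpha_{K_p}$ lies in the group generated by
$$
(-1,-1),\qquad(-1,x),\qquad(-1,y),\qquad(x,y).
$$
These sixteen classes are distinguished by the set of quadrants on which they are non-zero. One quadrant corresponds to $(\pm x,\pm y)$. Two quadrants correspond to $(-1,\pm x)$, $(-1,\pm y)$ or $(-1,\pm xy)$, and four to $(-1,-1)$. All these classes have index $2$, which divides $n$.

Three quadrants correspond to $(-1,-1)+(\pm x,\pm y)$, whose index divides $4$. In this case the branch $y=0$ has $\Theta$ on both sides along one half, and on one side only along the other half. So the component $\Delta_j$ containing it meets $\Theta^\circ$, and $e_j$ is even. Condition (i) then forces $4\mid n$.
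\end{proof}

\subsection{Isotropy of quadratic forms}

\begin{proof}[Proof of Theorem \ref{th:quad}]
For the first assertion we must deduce isotropy at a closed point $p$ from isotropy at the divisors. Choose parameters $x,y\in\Oo_{S,p}$ with $\Delta\subset\{xy=0\}$. Over $K_p$ we have
$$
q\;\simeq\;q_1\perp xq_2\perp yq_3\perp xyq_4,
$$
where the $q_l$ are defined over the residue field $k(p)$. Let $D$ be the divisor given by $y=0$ near $p$. Then $K_D\subset k(p)((x))((y))$. By Springer's theorem one of the $q_l$ is isotropic, and hence so is $q$ over $K_p$.

For the second assertion, let $q=\varphi\perp\langle-a\rangle$, where $\varphi$ has dimension $4$ and both $\varphi$ and $a$ are totally positive. If $\R(D)$ is not real, one of the two residue forms at $D$ has dimension at least $3$. If $\R(D)$ is real, totally positive elements have even valuation and totally positive residue, so $q$ has a totally indefinite residue form of dimension $5$. In both cases $q$ is isotropic over $K_D$, by (T1) and Hensel's lemma.

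Here $\Theta=U(\R)$, and the two sheets are distinguished by the sign of the last coordinate. Along the real components of $\Delta$ we can normalize the last coordinate of $y_j$ to be $1$. The sheet on which this coordinate is positive is then a section of the extended cover. So $\kappa(q)=0$, the form $q$ is isotropic, and $\varphi$ represents $a$.
\end{proof}

\subsection{A non-trivial FKMM-invariant over the plane}

The global condition in Theorem \ref{th:index} is needed even for the simplest field.

\begin{proposition}
Let $K=\R(x,y)$, $r=x^2+y^2$ and $f=(r-1)(r-4)$. The class
$$
\alpha=(-1,f)+(x,r)
$$
has index $4$, although it has index at most $2$ over the completion of $K$ at every divisorial valuation.
\end{proposition}
\begin{proof}
The class $(x,r)$ vanishes at all real points. So $\Theta^\circ$ is the annulus $1<r<4$, for an adapted model obtained from $\mathbb P^2$ by blowing up away from the closed annulus. The class $\alpha$ is unramified along every curve which meets the open annulus, so condition (i) holds with $n=2$. By the proof of Theorem \ref{th:index}, the index divides $2$ over every $K_P$. This passes to all blow-ups, and hence to all divisorial valuations.

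An Albert form of $\alpha$ is $\langle-1,f,f,-r\rangle\perp\langle-x,xr\rangle$. Its second summand is isometric to
$$
h(u,v)=-xu^2-2yuv+xv^2 .
$$
On the annulus the first summand is negative definite, and $h$ has signature $(1,1)$. Over each circle $r=\rho$ the positive eigenline of $h$ is a M\"obius band.

Suppose that the Albert form has an isotropic vector, which we take with coprime polynomial entries. These entries have finitely many common zeros. Choose a circle $r=\rho$ in the annulus which avoids them. On this circle the last two entries form a non-zero vector on which $h\geqslant0$. Its projection to the positive eigenline is a nowhere vanishing section of a M\"obius band, which is impossible. Thus the Albert form is anisotropic and $\ind(\alpha)=4$. By Theorem \ref{th:index}, $\kappa(\alpha)\neq0$.
\end{proof}

\appendix

\section{Two facts about parahoric group schemes}

The following statements are standard consequences of Bruhat--Tits theory \cite{BT,KP}. We include the arguments to show where simple connectedness is used.

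\begin{lemma}\label{lem:BT}
Let $L$ be a complete discretely valued field with valuation ring $\Oo$ and residue characteristic zero. Let $G$ be a semisimple simply connected $L$-group, and $\Pp$ a parahoric model of $G$.
\begin{enumerate}
\item[(i)] Every generically trivial $\Pp$-torsor over $\Oo$ is trivial.
\item[(ii)] $G(L)=G(L)^+\,\Pp(\Oo)$, where $G(L)^+$ is the subgroup generated by the unipotent elements.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $L'$ be the maximal unramified extension of $L$, with valuation ring $\Oo'$. Since $G$ is simply connected, $G(L')$ acts on its building by type-preserving automorphisms. Moreover $\Pp(\Oo')$ is the full stabilizer of a Galois-stable facet $\mathcal F$.

A generically trivial torsor is given by a cocycle $\tau\mapsto g^{-1}\tau(g)\in\Pp(\Oo')$, with $g\in G(L')$. Then $g\mathcal F$ is a Galois-stable facet of the same type as $\mathcal F$. The group $G(L)$ is transitive on the maximal Galois-stable facets and preserves types. Hence $g\mathcal F=h\mathcal F$ for some $h\in G(L)$. Now $h^{-1}g$ lies in $\Pp(\Oo')$ and trivializes the cocycle.

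(ii) We may assume that $G$ is almost simple over $L$. If $G$ is anisotropic, then $G(L)=\Pp(\Oo)$. Otherwise let $I\subset\Pp(\Oo)$ be an Iwahori subgroup. Since $G$ is simply connected, $I$ belongs to a Tits system of the whole group $G(L)$. Its simple reflections are represented by products of three unipotent elements. The subgroup $G(L)^+$ is normal, so $G(L)^+I$ is a group. It contains $I$ and representatives of all simple reflections, and therefore equals $G(L)$.
\end{proof}

\end{document}
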